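# Every proper minor-closed class of graphs is smooth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $g_n$ and $u_n$ count the labelled and unlabelled $n$-vertex graphs in an infinite proper minor-closed class. We prove that $g_n/(ng_{n-1})$ and $u_n/u_{n-1}$ both converge. This proves the growth constant conjecture of Bernardi, Noy and Welsh, and McDiarmid's stronger smoothness conjecture, including its weighted form. We then determine which decomposable minor-closed classes have a 0–1 law. We also show that the probability that a random unlabelled planar graph is connected has a limit in $(0,1)$.

## 1. Introduction

Graphs are finite and simple. Throughout, $\mathcal G$ is a minor-closed class that contains arbitrarily large graphs but not all graphs. Write $|G|$, $e(G)$ and $\kappa(G)$ for the numbers of vertices, edges and components of $G$. For fixed $\lambda,\nu>0$ put
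$$g_n=\sum_{G\in\mathcal G,\ V(G)=[n]}\lambda^{e(G)}\nu^{\kappa(G)}.$$
Ordinary counting is the case $\lambda=\nu=1$. Let $\mathcal U_n$ be the set of unlabelled $n$-vertex graphs in $\mathcal G$, and let $u_n=|\mathcal U_n|$.

### Previous results

The sequence $g_n/n!$ grows at most exponentially (Norine, Seymour, Thomas and Wollan [20]), and so does $u_n$ (Amini, Fomin and Saurabh [2]). Bernardi, Noy and Welsh [4] conjectured that $(g_n/n!)^{1/n}$ always converges when $\lambda=\nu=1$. McDiarmid [16, §1.1] conjectured this for all weights. He further conjectured that whenever the limit is positive the class is *smooth*, meaning that $g_n/(ng_{n-1})$ converges.

The known general results need additional closure properties. A minor-closed class is *decomposable* if its excluded minors are connected, and *addable* if they are 2-connected.

- McDiarmid, Steger and Welsh [19] proved that addable classes have a growth constant.
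- Bender, Canfield and Richmond [3] proved smoothness for graphs on a fixed surface.
- McDiarmid proved smoothness for addable classes [15], and for certain weighted classes closed under adding bridges [16].
- McDiarmid [18] also treated classes closed under adding and deleting leaves that have a suitable addable subclass with the same radius of convergence.

Various other classes have been enumerated individually; see Bousquet-Mélou and Weller [6].

Less is known about $u_n$. Planar graphs have an unlabelled growth constant [10]. Precise asymptotics are known for subcritical classes [11] and, recently, for cubic planar graphs [22]. To my knowledge, convergence of $u_n/u_{n-1}$ was open even for planar graphs.

### New results

A *comb* is a path with a new leaf attached to each vertex. A *fan* is a path together with a new vertex adjacent to all its vertices.

**Theorem A.** For every $\mathcal G$ and all $\lambda,\nu>0$, the ratio $g_n/(ng_{n-1})$ tends to a finite limit $\gamma$. In particular, $(g_n/n!)^{1/n}\to\gamma$. If $\mathcal G$ omits a path then $\gamma=0$, and otherwise $\gamma\ge\lambda$.

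**Theorem B.** For every $\mathcal G$, the ratio $u_n/u_{n-1}$ tends to a limit $\tilde\gamma\in[1,\infty)$. We have $\tilde\gamma=1$ if and only if $\mathcal G$ omits some comb and some fan.

**Corollary C.** Let $\mathcal G$ be decomposable. It has a labelled monadic second-order 0–1 law if and only if it omits a path. It has an unlabelled one if and only if it omits a comb and a fan.

**Corollary D.** Let $\mathcal G$ be addable, for example the class of planar graphs. Let $c_k$ count the connected graphs in $\mathcal U_k$. A uniformly random member of $\mathcal U_n$ is connected with probability tending to
$$\prod_{k\ge1}(1-\tilde\gamma^{-k})^{c_k}\in(0,1).$$
The expected number of its vertices outside a largest component is bounded.

The last assertion proves Conjecture 3 of [17] for proper minor-closed classes.

### Method

The starting point is an idea of Burris and Yeats [8]. To prove a ratio limit for a series $F$, they write $F=F_0F_1$, where the ratio behaviour of $F_0$ is known. They then show that the terms of the convolution in which $F_0$ has small index are negligible.

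A general minor-closed class has no exponential formula to supply such a factor. Instead we write its generating function as a sum of products, with factors $(1-x)^{-m}$ recording the lengths of long paths of degree-two vertices. In the degenerate cases, the isolated vertices supply the factor. The main work is to show that these factors are typically large, and to control automorphisms.

Other ideas used here are smoothing by composition [3], pattern theorems [12, 19], encoding by separators [5], and approximate subadditivity [7].

## 2. Preliminaries

Constants may depend on $\mathcal G,\lambda,\nu$. We use four known facts.

- **(F1)** $\mathcal G$ has finitely many excluded minors [21]. Fix $h$ with $|H|+e(H)\le h$ for each of them.
- **(F2)** There is an integer $d\ge1$ such that every graph in $\mathcal G$ has average degree at most $d$ [14].
- **(F3)** For $K\ge1$, every $n$-vertex $G\in\mathcal G$ has a set $S$ of $O(n/\sqrt K)$ vertices such that all components of $G-S$ have at most $K$ vertices. This is the separator theorem of [1], iterated as in [13].
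- **(F4)** $u_n\le e^{O(n)}$ [2].

We treat two models together. For $G\in\mathcal U_n$ put
$$w(G)=1\quad\text{(unlabelled model)},\qquad w(G)=\frac{\lambda^{e(G)-|G|}\nu^{\kappa(G)}}{|\mathrm{Aut}\,G|}\quad\text{(labelled model)}.$$
Let $f_n=\sum_{G\in\mathcal U_n}w(G)$, so that $f_n=u_n$ or $f_n=\lambda^{-n}g_n/n!$. Probabilities refer to the distribution $w/f_n$, and "whp" means with probability tending to 1.

In the labelled model we may equally work with graphs on $[n]$, weighted by the numerator of $w$. This numerator is $e^{O(n)}$ and is unchanged by subdividing an edge. It changes by a bounded factor when an edge or an isolated vertex is deleted.

The **main case** is the labelled model when $\mathcal G$ contains all paths, or the unlabelled model when $\mathcal G$ contains all combs or all fans. In the main case $f_n$ is bounded below by a positive constant.

### Threads and twins

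A *branch vertex* is a vertex of degree at least 3. A *thread* is a component of the subgraph induced by the vertices of degree exactly 2. It is either a path or a cycle component of $G$.

For a connected vertex set $P$, let $N(P)$ be its set of neighbours outside $P$. Two such sets $P,Q$ are *twins* if $N(P)=N(Q)$ and some isomorphism $G[P\cup N(P)]\to G[Q\cup N(Q)]$ fixes $N(P)$ pointwise. The twins of $P$ are components of $G-N(P)$.

A *$k$-piece* is a connected set $P$ with $|P|\le k$ and $|N(P)|\le k$. For $M>2k$, a *$(k,M)$-bundle* is a twin class of $k$-pieces with at least $M$ members. Each member of a bundle is a component of the subgraph induced by the vertices of degree at most $2k$. Hence the members of all the $(k,M)$-bundles are pairwise disjoint and nonadjacent.

Call an $n$-vertex graph *$(k,M)$-rich* if its $(k,M)$-bundles have at least $n/k$ members in total. Twins can be permuted freely. So such a graph has at least $(M/e)^{n/k}$ automorphisms, and at least $n/k$ vertices in orbits of size at least $M$.

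The first lemma is standard.

**Lemma 1.** Let $G\in\mathcal G$ and $X\subseteq V(G)$. At most $d|X|$ components of $G-X$ have more than $d+1$ neighbours. The components with at most $k$ vertices lie in $O_k(|X|+1)$ twin classes.

*Proof.* Process the components in turn. If a component has two currently nonadjacent neighbours, contract it into one of them. Each contraction adds an edge inside $X$, so at most $d|X|$ components are contracted. The neighbourhood of every other component is a clique in the final graph on $X$. That graph is $d$-degenerate, so it has at most $2^d|X|+1$ cliques, each of size at most $d+1$. ∎

**Lemma 2.** The following operations preserve membership in $\mathcal G$:

(a) adding a twin to a twin class of $k$-pieces that has at least $h+k$ members;

(b) subdividing an edge of a thread that has at least $h+3$ vertices.

*Proof.* Let $G\in\mathcal G$, and suppose that the new graph contains a model of an excluded minor $H$.

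(a) Let $N$ be the common neighbourhood. Select a vertex in each branch set and an edge representing each edge of $H$. In each branch set $B$ meeting $N$, select $|B\cap N|-1$ paths, internally disjoint from $N$, that together connect $B\cap N$.

We have selected at most $h+k$ objects, and each meets at most one member of the twin class. Delete the members that meet no selected object. The branch sets stay nonempty and connected, and the required edges remain. Thus $H$ is a minor of $G$, a contradiction.

(b) If the model omits a vertex of the thread, or has an edge of the thread inside a branch set, then $H$ is a minor of $G$. Otherwise all but at most two vertices of the thread are singleton branch sets. This contradicts $|H|\le h$. ∎

**Lemma 3.** Fix a function $M(k)>2k$, integers $L,b\ge1$, and $\eta>0$. There are $\alpha>0$ and $k_0$ with the following property. A graph $G\in\mathcal G$ of sufficiently large order $n$ is $(k,M(k))$-rich for some $k\le k_0$ whenever one of these conditions holds:

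(a) $G$ does not have $\alpha n$ disjoint $L$-vertex paths;

(b) $G$ has at least $\eta n$ components;

(c) every path of $G$ contains at most $b$ branch vertices, and fewer than $n/2$ vertices lie on threads with at least $L$ vertices.

*Proof.* Otherwise take a sequence of counterexamples, where the $j$th has $n\ge j$, $\alpha=1/j$ and $k_0=j$. We pass to subsequences freely.

It suffices to find sets $X$ of size $o(n)$ such that $G-X$ has at least $cn$ components, for a fixed $c>0$. Indeed, at least $cn/2$ of these components have at most $2/c$ vertices. Fix $k\ge\max(3/c,d+1)$. By Lemma 1, all but $o(n)$ of them are $k$-pieces, and they lie in $o(n)$ twin classes. So all but $o(n)$ belong to $(k,M(k))$-bundles, a contradiction.

In case (b), take $X=\emptyset$.

In the other cases we use depth-first search forests. With respect to such a forest, every connected subgraph has a vertex that is an ancestor of all its vertices.

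In case (a), delete a maximal family of disjoint $L$-vertex paths, which has $o(n)$ vertices. A depth-first search forest of the rest has fewer than $L$ levels. We may assume that the proportion of vertices at each level converges. Take the first level with a positive limit, and let $X$ consist of the deleted vertices and all earlier levels. The vertices of the chosen level lie in distinct components of $G-X$.

In case (c), suppose first that there are $o(n)$ branch vertices, and let $X$ be the set of them. Each component of $G-X$ consists of at most one thread and at most two further vertices. Hence there are at least $n/(2L+4)$ components.

Otherwise we may assume that there are linearly many branch vertices. Take a depth-first search forest, rooted at branch vertices wherever possible. Define the level of a branch vertex to be the number of branch vertices among its proper ancestors. There are at most $b$ levels. Choose the first level with positive limiting proportion, and let $X$ consist of the branch vertices at earlier levels.

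Consider a path between two vertices of the chosen level. Its highest vertex is a proper ancestor of both ends. That vertex is either the root or has a parent besides its two neighbours on the path. It is therefore a branch vertex, and so lies in $X$. ∎

The second assertion of the next lemma is essentially in [4].

**Lemma 4.** If $\mathcal G$ contains all combs or all fans, then $\limsup u_n^{1/n}>1$. Otherwise there is $b$ such that every path in every graph of $\mathcal G$ contains at most $b$ branch vertices.

*Proof.* In a comb or fan on a $t$-vertex path, keep an arbitrary subset of the $t$ other edges. The subset is determined by the resulting unlabelled graph together with at most three distinguished vertices. This proves the first assertion.

Now suppose that a path $P$ has very many branch vertices. At each one choose an edge outside $E(P)$. The chosen edges contain a large star or a large matching.

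In a star, all leaves but at most one lie on $P$, which gives a large fan minor. A large matching whose edges each have an end outside $P$ gives a large comb minor.

There remains a large matching of chords of $P$. Either many of the intervals they span share an edge, or many are pairwise disjoint. In the first case, the part of $P$ on one side of the shared edge is the spine of a large comb minor. In the second, reroute $P$ along the chords and use the first interior vertex of each interval as a tooth. ∎

## 3. Growth constants

For a large integer $q$, define
$$n_0=q,\qquad n_{i+1}=2n_i-\lceil n_i^{9/10}\rceil. \tag{1}$$

**Lemma 5.** Suppose that $\phi\ge0$ and $\phi(n_{i+1})\le2\phi(n_i)+n_i^{19/20}$ for all $i$. Then
$$\sup_i\frac{\phi(n_i)}{n_i}\le(1+\varepsilon_q)\Big(\frac{\phi(q)}q+\varepsilon_q\Big),$$
where $\varepsilon_q$ depends only on $q$ and tends to 0.

*Proof.* We have $(3/2)^iq\le n_i\le2^iq$. By induction,
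$$\frac{\phi(n_i)}{2^iq}\le\frac{\phi(q)}q+\sum_jn_j^{-1/20},\qquad \frac{n_i}{2^iq}\ge\prod_j(1-n_j^{-1/10}).$$
As $q\to\infty$, the sum tends to 0 and the product tends to 1. ∎

**Proposition 6.** In the main case there is $\rho\in(0,1]$ such that
$$f_n=\rho^{-n}e^{o(n)}. \tag{2}$$
In the unlabelled model, $\rho<1$.

*Proof.* Let $n$ be large, let $a,b\le n$, and suppose that $s=a+b-n\ge n^{4/5}$. We claim that
$$f_n\le n^{3s}f_af_b. \tag{3}$$

Given $G$, apply (F3) with $K=\sqrt n$, so that $|S|=O(n^{3/4})$. Add components of $G-S$ to $S$ to obtain a set $A$ with $a-\sqrt n\le|A|\le a$. Let $B$ consist of $S$ and the remaining components. Then $|B|\le b$. Enlarge the two sets to have exactly $a$ and $b$ vertices. Now $G=G[A]\cup G[B]$ and $|A\cap B|=s$.

An unlabelled $G$ is determined by the unlabelled graphs $G[A]$, $G[B]$ and two lists of $s$ vertices to be identified. This gives (3).

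In the labelled model, there are $n!/((a-s)!(b-s)!s!)$ choices for $(A,B)$. The quantities $|G|$, $e(G)$ and $\kappa(G)$ are additive over the two parts up to $O(s)$. So $f_n\le e^{O(s)}n^{2s}f_af_b$, and (3) follows again.

Put $\phi(n)=\log f_n+c$, with $c\ge0$ chosen so that $\phi\ge0$. Let $\ell_-$ and $\ell_+$ be the lower and upper limits of $\phi(n)/n$. They are finite by (F4). Suppose that $\ell_-<\ell<\ell_+$. By (3) and Lemma 5, we can choose $q$ so that $\phi(n_i)\le\ell n_i$ for all $i$.

For each large $n$, some $n_i$ lies in $[n/3,2n/3]$. Apply (3) with $a=n_i$ and $s=\lceil n^{4/5}\rceil$. This gives $\ell_+\le\ell/3+2\ell_+/3$, a contradiction. Hence (2) holds. The last assertion follows from Lemma 4. ∎

## 4. Large orbits are rare

This section concerns the unlabelled main case. Let $\ell_K(G)$ be the number of vertices whose orbit under $\mathrm{Aut}\,G$ has more than $K$ elements.

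**Proposition 7.** For every $\varepsilon>0$ there is $K$ such that
$$\sum_{G\in\mathcal U_n}\rho^{\,n-\ell_K(G)/2}=O(e^{\varepsilon n}). \tag{4}$$
Consequently, for every $\eta>0$ there is $K$ such that $\Pr(\ell_K\ge\eta n)$ is exponentially small.

*Proof.* The consequence follows from (2), (4) and $\rho<1$. To prove (4), fix a large integer $q$.

A *triple* $(G,g,B)$ consists of a graph $G\in\mathcal G$, an automorphism $g$, and a $g$-invariant vertex set $B$. Let $\beta(G,g,B)$ be the largest number of vertices that can be covered by disjoint connected $g$-invariant sets, each avoiding $B$ and having at most $q$ vertices. Define
$$\omega(G,g,B)=\rho^{(|G|+\beta)/2}q^{-3|B|},\qquad W_m=\frac1{m!}\sum_{\text{triples on }[m]}\omega,\qquad W_n^*=\max_{m\le n}W_m.$$
Note that $W_n^*\ge W_0=1$.

**Step 1: $\log W_q^*=o(q)$ as $q\to\infty$.**

Let $m\le q$. Then $\beta$ is the total size of the $g$-invariant components of $G-B$. Fix $m$, $b=|B|$ and $\beta$.

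List the elements of $B$ in some order $\vec B$, and let $\sigma\in S_b$ describe $g|_B$. Let $\Lambda$ be the pointwise stabiliser of $B$ in $\mathrm{Aut}\,G$. The structure $(G,\vec B)$ has $m!/|\Lambda|$ labellings, and at most $|\Lambda|$ automorphisms induce $\sigma$. So the number of triples, divided by $m!$, is at most the number of isomorphism types of $(G,\vec B,\sigma)$ that occur.

Partition the components of $G-B$ into twin classes. The map $g$ permutes these classes. Select one component from each $g$-orbit of classes, and let $Y$ be the union of the selected components. They lie in distinct $g$-orbits of components, so
$$|B\cup Y|\le b+\beta+\frac{m-b-\beta}2=\frac{m+\beta+b}2.$$

The type of $(G,\vec B,\sigma)$ is determined by $G[B\cup Y]$, the list $\vec B$, the permutation $\sigma$, and the size of the twin class of each selected component. Indeed, the other classes in an orbit are obtained by applying powers of $\sigma$ to the attachments, and they have the same size.

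By (2), there are at most $e^{o(q)}\rho^{-(m+\beta+b)/2}$ choices for $G[B\cup Y]$, uniformly in $m,b,\beta$. There are at most $q^{2b}$ choices for $\vec B$ and $\sigma$.

Fix an integer $k$. By Lemma 1, the number $j$ of selected components is at most $q/k+C_k(b+1)$. The class sizes are $j$ positive integers with sum at most $q$. The number of choices for them is at most
$$\binom qj\le k^j(1+1/k)^q\le k^je^{q/k}.$$
The contribution to $W_m$ is therefore at most
$$e^{o(q)}\,k^{C_k}\,e^{q(1+\log k)/k}\big(\rho^{-1/2}k^{C_k}/q\big)^b.$$
Sum over $b$ and $\beta$, let $q\to\infty$, and then let $k\to\infty$. This proves Step 1.

**Step 2: for large $q$, the sequence (1) satisfies $W^*_{n_{i+1}}\le\exp(n_i^{19/20})\,(W^*_{n_i})^2$.**

Write $n=n_i\ge q$. The implied constants in this step do not depend on $q$. Consider a triple on $[m]$, where $m\le n_{i+1}$.

Let $D$ be the union of the cycles of $g$ of length greater than $n^{1/10}$. There are $O(n^{9/10})$ such cycles. An edge meeting $D$ has a $g$-orbit of size at least $n^{1/10}/2$. By (F2), these edges form $O(n^{9/10})$ orbits.

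Apply (F3) to $G-D$ with $K=\sqrt n$. Let $S$ be the union of the cycles of $g$ that meet the separator. Then $s=|S|=O(n^{17/20})$. Each $g$-orbit of components of $G-D-S$ has at most $n^{3/5}$ vertices in total.

Divide these orbits as evenly as possible between two sides, and add $S$ to both. We obtain invariant sets $V_1,V_2$ with
$$G-D=G[V_1]\cup G[V_2],\qquad V_1\cap V_2=S,\qquad m_j:=|V_j|\le m/2+O(n^{17/20})\le n.$$
Consider the triples $(G[V_j],\,g|_{V_j},\,(B\cap V_j)\cup S)$, with parameters $\beta_j$ and weights $\omega_j$. We have $\beta\ge\beta_1+\beta_2$ and $m\ge m_1+m_2-s$. Hence
$$\omega\le\rho^{-s/2}q^{6s}\omega_1\omega_2.$$

For given sizes, the original triple is determined by the following data:

- the sets $D,V_1,V_2$, with $m!/(|D|!\,s!\,(m_1-s)!\,(m_2-s)!)$ choices;
- the permutation $g|_D$, with at most $|D|!$ choices;
- the two smaller triples, of total weight at most $m_1!\,m_2!\,(W_n^*)^2$;
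- the set $B\cap(S\cup D)$, and one edge from each orbit meeting $D$, with $\exp(O(n^{9/10}\log n))$ choices.

Multiplying and summing over the sizes gives $W_m\le\exp(O(n^{9/10}\log n))(W_n^*)^2$. This proves Step 2.

**Step 3: conclusion.**

Apply Lemma 5 to the nondecreasing function $\log W_n^*$. By Steps 1 and 2, we can fix $q$ so that $W_n\le e^{\varepsilon n/2}$ for all $n\ge q$. Keep only the triples with $B=\emptyset$, and let $g$ be uniform in $\mathrm{Aut}\,G$. Jensen's inequality gives
$$\sum_{G\in\mathcal U_n}\rho^{(n+\mathbb E_g\beta)/2}\le\sum_{G\in\mathcal U_n}\mathbb E_g\,\rho^{(n+\beta)/2}\le W_n\le e^{\varepsilon n/2}. \tag{5}$$

Let $\Delta\ge2$. In a family attaining $\beta$, the sets that contain a vertex of degree greater than $\Delta$ cover at most $qdn/\Delta$ vertices. For any other covered vertex $v$, there is a path from $v$ to $g(v)$ with at most $q$ vertices, all of degree at most $\Delta$. This confines $g(v)$ to a set of at most $\Delta^q$ vertices that does not depend on $g$. Since $g(v)$ is uniform on the orbit of $v$,
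$$\mathbb E_g\beta\le n-\ell_K(G)+\big(qd/\Delta+\Delta^q/K\big)n.$$
Choose $\Delta$ large and then $K$ large. Now (5) gives (4). ∎

## 5. Long threads are common

Assume that we are in the main case, in either model.

For each $k$ we can choose $M(k)$ so that whp the random graph is not $(k,M(k))$-rich. In the unlabelled model this follows from Proposition 7. In the labelled model, (F4) shows that the $(k,M)$-rich graphs have total weight at most $e^{O(n)}(M/e)^{-n/k}$, which is exponentially small for large $M$.

Lemma 3 therefore has two consequences.

- **(P1)** For every $L$ there is $\alpha>0$ such that whp there are at least $\alpha n$ disjoint $L$-vertex paths.
- **(P2)** $\mathbb E\,\kappa=o(n)$.

**Proposition 8.** For every $M\ge3$ there is $\delta>0$ such that whp at least $\delta n$ vertices lie on threads with at least $M$ vertices.

*Proof.* Call such vertices *deep*. Equivalently, a vertex is deep if it lies on an $M$-vertex path whose vertices all have degree 2. We first find many places where a deep vertex can be created by an operation that can be undone with a bounded amount of information.

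**Finding the places.** Put $L=(10d+5)M$ and take $\alpha$ from (P1). By (F3), there is a constant $K$ such that $G$ has a set $S$ of at most $\alpha n/2$ vertices whose removal leaves components of size at most $K$. Whp $G-S$ contains a family of $p\ge\alpha n/2\ge|S|$ disjoint $L$-vertex paths.

Let $p_P$ be the number of these paths in a component $P$, and consider only the components with $p_P\ge1$. Contracting each of them to a vertex, (F2) gives
$$\sum_P|N(P)|\le d(|S|+p)\le2dp.$$
Call $P$ *good* if $|N(P)|\le4dp_P$. The good components contain at least half of the paths, so there are at least $\alpha n/(4K)$ of them. Each satisfies $|P\cup N(P)|\le K':=(4d+1)K$.

**The operation.** Let $P$ be good. Take a spanning tree of $G[P]$ that contains its $p_P$ paths. For each vertex of $N(P)$ choose one edge into $P$. Let $Z$ consist of the ends of these edges in $P$, together with one arbitrary vertex of $P$. Then $|Z|\le5dp_P$.

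Let $T_0$ be the smallest subtree containing $Z$. At most $10dp_P$ vertices belong to $Z$ or have degree at least 3 in $T_0$. Some path $R$ of the family in $P$ therefore contains at most $10d$ such vertices.

Let $T$ be the smallest subtree containing $Z$ and both ends of $R$. Then $R\subseteq T$, and at most $10d+4$ vertices of $R$ belong to $Z$ or have degree different from 2 in $T$. So $R$ has $M$ consecutive vertices that lie outside $Z$ and have degree 2 in $T$. Let $v_P$ be one of them.

To *prune* $P$, delete $P\setminus V(T)$, and delete all edges meeting $P$ except those of $T$ and the chosen edges to $N(P)$. Afterwards $v_P$ is deep, and the neighbourhood of $V(T)$ is exactly $N(P)$.

**Counting.** There is $\theta>0$ such that whp we can fix $r=\lceil\theta n\rceil$ good components. In the unlabelled model we also require their vertices $v_P$ to lie in distinct orbits of $\mathrm{Aut}\,G$. This is possible by Proposition 7 with $\eta=\alpha/(8K)$.

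Let $0<\delta<\theta$ and $j=\lfloor\delta n\rfloor$. Let $\mathcal B$ be the set of graphs that have such a family but have at most $j$ deep vertices. For $G\in\mathcal B$, prune any $j$ of the $r$ components, and let $A$ be the set of the corresponding vertices $v_P$. This gives $\binom rj$ pairs $(G,A)$. In the unlabelled model they are pairwise non-isomorphic.

The resulting graph $G'$ lies in $\mathcal G$ and has $n-t$ vertices, for some $0\le t\le Kj$. At most $K'j$ vertices have had their neighbourhoods changed. Hence $G'$ has at most $j+2MK'j$ deep vertices.

Given $G'$, there are thus $e^{O(j)}$ choices for $A$. For each $v_P\in A$ there are boundedly many choices for $V(T)$, since it is a connected set of at most $K$ vertices, each of degree at most $K'$, containing $v_P$. This set determines $N(P)$. There are then boundedly many ways to restore the graph on $P\cup N(P)$.

In the labelled model, the deleted labels contribute a further factor $n!/(n-t)!$, and the weight changes by a factor $e^{O(j)}$. In both models we obtain
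$$\binom rj\,w(\mathcal B)\le C^j\sum_{t=0}^nf_{n-t},$$
where $C\ge1$ does not depend on $\delta$. By (2) and $\rho\le1$, the sum is at most $f_ne^{o(n)}$. Also $\binom rj\ge(\theta/\delta)^j$. Taking $\delta=\theta/(2C)$ gives $w(\mathcal B)\le2^{-j}e^{o(n)}f_n=o(f_n)$. ∎

## 6. The ratio limit in the main case

The next lemma is our form of the Burris–Yeats transfer argument. Its concentration step is in the spirit of [3].

**Lemma 9.** Suppose that (2) holds and that
$$\sum_nf_nx^n=\sum_{k,m\ge0}a_{k,m}\,\frac{x^k}{(1-x)^m},\qquad a_{k,m}\ge0.$$
Put $t_{k,m}(y)=a_{k,m}[x^y](1-x)^{-m}$, so that $f_n$ is the sum of the terms $t_{k,m}(y)$ with $k+y=n$. Suppose that, for some $\delta>0$, the terms with $m+y<\delta n$ sum to $o(f_n)$. Then $f_{n-1}/f_n\to\rho$.

*Proof.* Fix $0<\varepsilon<\rho$, and put $j=\lfloor\varepsilon\delta n/2\rfloor$. Consider a nonzero term $t(y)=t_{k,m}(y)$ with $m+y\ge\delta n$. Then $m\ge1$, and
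$$\xi(y):=\frac{t(y)}{t(y+1)}=\frac{y+1}{m+y}$$
is nondecreasing in $y$.

If $\xi(y)<\rho-\varepsilon$, then $\xi(y+j)\le\rho-\varepsilon/2$. So $t(y)\le(\rho-\varepsilon/2)^jt(y+j)$, and these terms sum to at most $(\rho-\varepsilon/2)^jf_{n+j}$.

If $\xi(y)>\rho+\varepsilon$, then $y\ge j$ and $\xi(y-j)\ge\rho+\varepsilon/2$. These terms sum to at most $(\rho+\varepsilon/2)^{-j}f_{n-j}$.

By (2), both bounds are $o(f_n)$. Hence the terms with $m+y\ge\delta n$ and $|\xi(y)-\rho|\le\varepsilon$ sum to $(1-o(1))f_n$. Replacing $y$ by $y+1$, or by $y-1$, in these terms gives
$$f_{n+1}\ge\frac{1-o(1)}{\rho+\varepsilon}f_n,\qquad f_{n-1}\ge(\rho-\varepsilon-o(1))f_n.$$
Let $\varepsilon\to0$. ∎

### 6.1 The labelled model

Put $M=h+3$. A *site* is a thread that is a path and has at least $M$ vertices. The *core* of $G$ is obtained by shortening every site to $M$ vertices. It is a minor of $G$.

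Let $C\in\mathcal G$ be a core with $s=s(C)$ sites. For $a\in\mathbb Z_{\ge0}^s$, let $C(a)$ be obtained by inserting $a_i$ vertices into the $i$th site, and write $|a|=\sum a_i$. By Lemma 2, every $C(a)$ belongs to $\mathcal G$.

Isomorphisms $C(a)\to C(a')$ correspond bijectively to automorphisms of $C$ that carry $a$ to $a'$. The orbit–stabiliser formula therefore gives
$$\sum_nf_nx^n=\sum_Cw(C)\frac{x^{|C|}}{(1-x)^{s(C)}}.$$

Deleting an edge of a cycle component can be undone once the resulting component is specified. So the expected number of vertices on cycle components is at most $\lambda\,\mathbb E\kappa$, which is $o(n)$ by (P2). Proposition 8 now shows that whp $Ms+|a|\ge\delta n/2$.

Lemma 9 applies, and gives $g_n/(ng_{n-1})\to\lambda/\rho\ge\lambda$.

### 6.2 The unlabelled model

Here $\rho<1$. Choose $M\ge h+3$ with
$$\rho^{M/4}\le(1-\rho)/2. \tag{6}$$
Now let all threads with at least $M$ vertices be sites, including cycles. Define cores and $C(a)$ as before.

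The unlabelled graphs with core $C$ correspond to the classes $[a]$ of vectors under $\Gamma=\mathrm{Aut}\,C$. Put $H_C(x)=\sum_{[a]}x^{|a|}$, so that
$$\sum_nu_nx^n=\sum_Cx^{|C|}H_C(x).$$

Say that $a$ has a *peak* on a $\Gamma$-orbit $O$ of sites if its maximum on $O$ is attained only once. Let $m(a)$ be the number of orbits with a peak. To *reduce* $a$, lower each peak to the least nonnegative value at which it remains a peak.

Reduction commutes with $\Gamma$, and the amount removed on each orbit is $\Gamma$-invariant. Thus a class $[a]$ is specified by a reduced class $[b]$ and $m(b)=m(a)$ arbitrary nonnegative integers. Therefore
$$H_C(x)=\sum_{[b]\text{ reduced}}\frac{x^{|b|}}{(1-x)^{m(b)}}.$$
By Lemma 9, it suffices to show that whp $m(a)\ge\delta'n$ for some $\delta'>0$. By (2), we may discard any family of at most $\rho^{-n}e^{-cn}$ graphs, where $c>0$ is fixed.

**(i) There are many sites.** By Proposition 8, whp $Ms+|a|\ge\delta n$. Let $0<\delta_1\le\delta/(2M)$. If also $s<\delta_1n$, then $|C|\le(1-\delta/2)n$. Given $C$, there are at most $\binom ns$ choices for $a$. The number of these graphs is at most
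$$\rho^{-(1-\delta/2)n}(e/\delta_1)^{\delta_1n}e^{o(n)}.$$
Fix $\delta_1$ small enough that they can be discarded.

**(ii) Many sites have small orbits.** Take $K$ from (4) with $\varepsilon=\delta_1/2$. Consider the cores with $|C|\le n$ and $s\ge\delta_1n$ in which at least half of the sites have $\Gamma$-orbits larger than $K$. They satisfy $\ell_K(C)\ge Ms/2$. By (6),
$$\rho^{|C|}H_C(\rho)\le\rho^{|C|}(1-\rho)^{-s}\le2^{-s}\rho^{|C|-\ell_K(C)/2}.$$
By (4), the sum over these cores is $O(2^{-\delta_1n}e^{\delta_1n/2})$. So the graphs with these cores can be discarded.

**(iii) There are many peaks.** Each remaining core has orbits of sites $O_1,\dots,O_r$, each of size at most $K$, with $r\ge\delta_1n/(2K)$. Fix such a core, and give each class $[a]$ probability $\rho^{|a|}/H_C(\rho)$.

Condition on the class of the restriction of $a$ to $O_1\cup\dots\cup O_{i-1}$. Fix a representative of that class, and let $\Lambda\le\Gamma$ be its stabiliser. The possible classes $[a]$ then correspond to the $\Lambda$-classes of vectors on the other sites.

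For a subgroup $\Lambda'\le\Gamma$, let $Z(\Lambda')$ be the sum of $\rho^{|v|}$ over the $\Lambda'$-classes of vectors $v$ on the sites outside $O_1\cup\dots\cup O_i$. The $\Lambda$-class of a vector $c$ on $O_i$ has conditional probability proportional to $\rho^{|c|}Z(\Lambda_c)$, where $\Lambda_c$ is its stabiliser.

Let $c_0$ take the distinct values $0,1,\dots,|O_i|-1$. Then $\Lambda_{c_0}\le\Lambda_c$ for every $c$. A smaller group has at least as many classes in each degree, so $Z(\Lambda_{c_0})\ge Z(\Lambda_c)$. The conditional probability of a peak on $O_i$ is therefore at least
$$\frac{\rho^{|c_0|}}{\sum_c\rho^{|c|}}\ge p:=\rho^{K^2}(1-\rho)^K.$$

Hence $m(a)$ stochastically dominates a binomial variable with parameters $r,p$. By Chernoff's bound, $\Pr(m(a)<pr/2)\le e^{-pr/8}$. Put $\delta'=p\delta_1/(4K)$. The number of remaining $n$-vertex graphs with $m(a)<\delta'n$ is at most
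$$\rho^{-n}e^{-\delta'n/4}\sum_{|C|\le n}\rho^{|C|}H_C(\rho). \tag{7}$$

It remains to bound the sum in (7) by $e^{o(n)}$. Choose $A$ with $\rho^{A/2}\le1-\sqrt\rho$. For each core with $|C|\le n$, the classes with $|a|>An$ contribute at most $\rho^{An/2}(1-\sqrt\rho)^{-n}\le1$ to $H_C(\rho)$. The other classes give distinct graphs with at most $(A+1)n$ vertices. So the sum is at most
$$2\sum_{k\le(A+1)n}u_k\rho^k=e^{o(n)}.$$

Lemma 9 now gives $u_n/u_{n-1}\to1/\rho>1$.

## 7. The remaining cases

In both remaining cases we show that the number of isolated vertices tends to infinity in probability. Fix $J\ge1$ and $\varepsilon>0$. Call a graph *bad* if it has at most $J$ isolated vertices.

### 7.1 Labelled classes that omit a path

Let $M>\max(2k+1,J)$, and let $G$ be a bad $(k,M)$-rich graph on $[n]$. Choose a member $P$ of a bundle, in at least $n/k$ ways, and delete all edges meeting $P$.

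The new graph lies in $\mathcal G$ and has at most $J+k$ isolated vertices. The pair $(G,P)$ can be recovered from it by specifying a $(k,M-1)$-bundle and a list of at most $k$ isolated vertices. There are at most $n/(M-1)$ such bundles. Weights change by a factor bounded in terms of $k$. Therefore
$$\Pr(\text{bad and }(k,M)\text{-rich})=O_{k,J}(1/M),$$
uniformly in $n$.

Choose $M(k)$ so that this probability is at most $\varepsilon2^{-k}$. By Lemma 3(a), every sufficiently large graph in $\mathcal G$ is $(k,M(k))$-rich for some $k$. Hence $\Pr(\text{bad})\le\varepsilon$ for large $n$.

The expected number of isolated vertices thus tends to infinity. Deleting a marked isolated vertex shows that this expectation is at most $\nu ng_{n-1}/g_n$. So $g_n/(ng_{n-1})\to0$. Together with §6.1, this proves **Theorem A**. ∎

### 7.2 Unlabelled classes that omit a comb and a fan

We use the logarithmic derivative, as in [8]. Let a finite group act on a finite set of sites, which have invariant positive integer sizes $z_i$ with sum $z$. Let $A(y)$ count the classes of nonnegative integer vectors $a$ with $\sum z_ia_i=y$. Then, for $y\ge1$,
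$$A(y)\le\frac zy\sum_{y'<y}A(y'). \tag{8}$$

To see this, note that the vectors fixed by a group element $g$ have generating function $A_g(x)=\prod_c(1-x^{z_c})^{-1}$. Here $c$ runs over the cycles of $g$, and $z_c$ is the total size of $c$. Every coefficient of
$$\frac{xA_g'(x)}{A_g(x)}=\sum_c\frac{z_cx^{z_c}}{1-x^{z_c}}$$
is at most $z$, and the constant term is 0. So (8) holds for the coefficients of $A_g$. Averaging over $g$ proves (8), by Burnside's lemma.

We apply (8) to two kinds of bad graphs.

**Many twins.** Let $M>\max(2k,h+k,J)$, and consider the bad $(k,2M)$-rich graphs in $\mathcal U_n$. Take the $(k,M)$-bundles as sites. The size of a site is the number of vertices in one member. Form the core by reducing every site to $M$ members.

Changing the multiplicities of the sites, while keeping them at least $M$, changes the degrees only of vertices whose degrees stay above $2k$. So it creates and destroys no sites. The graphs with a given core $C$ therefore correspond to the $\mathrm{Aut}\,C$-classes of vectors of additional members. They all lie in $\mathcal G$ by Lemma 2. They are all bad, since $M>J$ means that the isolated vertices do not form a site.

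For the cores that occur, $y=n-|C|\ge n/(2k)$ and $z\le n/M$. By (8), the number of our graphs is at most $2k/M$ times the number of graphs that have one of these cores and fewer than $n$ vertices.

Pad each of these smaller graphs to order $n$ with isolated vertices. The result is in $\mathcal G$: add enough twins, and then delete their edges and any surplus vertices. This map is at most $(J+1)$-to-one. Hence
$$\Pr(\text{bad and }(k,2M)\text{-rich})\le2k(J+1)/M. \tag{9}$$

**Long threads.** Let $M\ge2h+8$. Consider the bad graphs in $\mathcal U_n$ with at least $n/2$ vertices on threads of at least $2M$ vertices. Use the sites and cores of §6.2 with this $M$, and give each site size 1. Now $y\ge n/4$ and $z\le n/M$. By (8), the number of these graphs is at most $4/M$ times the number of smaller graphs with the same cores. The smaller graphs are bad, and each has a thread with at least $M$ vertices.

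A *tip* is a vertex of degree 1 adjacent to a thread with at least $h+3$ vertices. A graph of $\mathcal G$ with a tip stays in $\mathcal G$ when isolated vertices are added. Indeed, we can lengthen the thread by Lemma 2 and then delete edges at its end.

If one of the smaller graphs has no tip, delete a middle edge of a thread with at least $M$ vertices. The result has exactly two tips, and joining them recovers the graph.

Now pad to order $n$ with isolated vertices. The resulting map into $\mathcal U_n$ is at most $2(J+1)$-to-one. So the graphs under consideration have probability at most
$$8(J+1)/M. \tag{10}$$

**Conclusion.** Choose $M$ in (10) so that the bound is at most $\varepsilon$. For each $k$, choose $M$ in (9) so that the bound is at most $\varepsilon2^{-k}$. By Lemmas 4 and 3(c), every sufficiently large bad graph is of one of the two kinds. Thus $\Pr(\text{bad})\le2\varepsilon$ for large $n$.

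By Lemma 2(a), adding an isolated vertex is a bijection from the graphs in $\mathcal U_{n-1}$ with at least $h+1$ isolated vertices to those in $\mathcal U_n$ with at least $h+2$. Each of these sets contains a proportion $1-o(1)$ of the graphs of its order. Hence $u_n/u_{n-1}\to1$. Together with §6.2, this proves **Theorem B**. ∎

## 8. Proofs of the corollaries

*Proof of Corollary C.* Take $\lambda=\nu=1$. We use Compton's theorems [9], as stated in [8]. They apply to a class that is closed under disjoint unions and components, and whose generating function has positive radius of convergence. If such a class contains the one-vertex graph, it has a labelled monadic second-order 0–1 law exactly when $ng_{n-1}/g_n\to\infty$. It has an unlabelled one exactly when $u_{n-1}/u_n\to1$. Both radii are positive by (F4), so Theorems A and B give the result. ∎

*Proof of Corollary D.* An addable class is closed under disjoint unions and under adding an edge between two components. It contains all combs, so $\rho=1/\tilde\gamma<1$.

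Joining a new vertex to one vertex of each component shows that $c_n\ge u_{n-1}/n$. By Proposition 7, there is $K$ such that all but an exponentially small proportion of $\mathcal U_n$ have at least $n/(2K)$ vertex orbits. The same then holds for the connected graphs.

Let $u_n^\bullet$ and $c_n^\bullet$ count the corresponding unlabelled graphs with a root vertex. It follows that, for some $\theta>0$ and all $n\ge1$,
$$u_n^\bullet\ge\theta nu_n,\qquad c_n^\bullet\ge\theta nc_n.$$

Join the root of a rooted connected graph to the root of a rooted graph. This is an injection into the graphs with a marked oriented bridge, so $\sum_kc_k^\bullet u_{n-k}^\bullet\le2nu_n$. Consequently
$$\sum_{k\le n/2}kc_k\frac{u_{n-k}}{u_n}\le4\theta^{-2}. \tag{11}$$

For distinct connected graphs $H_1,\dots,H_r\in\mathcal G$, the probability of having at least $j_i$ components isomorphic to $H_i$ for every $i$ is
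$$u_{n-\sum j_i|H_i|}\big/u_n. \tag{12}$$

By Theorem B, $\sum_{i\le m}u_i=O(u_m)$. So (12) shows that the expected number of $k$-vertex components is $O(c_ku_{n-k}/u_n)$, uniformly in $k$. Every component other than a largest one has at most $n/2$ vertices. Hence (11) bounds the expected number of vertices outside a largest component.

By Theorem B again, (12) tends to $\prod_i\rho^{j_i|H_i|}$. The component counts therefore converge jointly to independent geometric variables. In particular, the probability that no component has at most $R$ vertices tends to $\prod_{k\le R}(1-\rho^k)^{c_k}$. For $n>R$, Markov's inequality shows that this probability differs from the probability of being connected by $O(1/R)$. Letting $R\to\infty$ gives the stated limit.

Finally, (11) and Fatou's lemma give $\sum_kkc_k\rho^k<\infty$. So the infinite product lies in $(0,1)$. ∎
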